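\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ad}{Ad}
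\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Gaps for totally geodesic submanifolds]{Isoperimetric and critical exponent gaps for totally geodesic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a discrete group of isometries of a symmetric space $X$ of noncompact type, and let $\Ga_P$ be the stabilizer of a totally geodesic subspace $P\subset X$ without Euclidean factor. Suppose that $\Ga$ is a lattice, or that $X$ has rank one and $\Ga$ is geometrically finite. We prove that $\Ga_P\bs P$ either has finite volume or has Cheeger constant at least $\eps(\Ga)>0$. For $P$ of rank one, this is a gap below the maximal critical exponent. Solan proved the case $X=\bH^3$ and raised the problem for other Lie groups. We also obtain a gap for the critical exponents of intersections of rank one lattices. The proofs use measures that are almost invariant in total variation, together with Ratner's theorem and superrigidity.
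\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
In an arithmetic hyperbolic $3$-manifold, an immersed geodesic plane with nonelementary fundamental group has finite area, by the theorem of Borel and Harish-Chandra \cite{BH62}. Nonarithmetic manifolds behave differently. They contain only finitely many geodesic planes of finite area \cite{MM22,BFMS21}, but they can contain planes of infinite area with large fundamental group. This article asks how close a totally geodesic submanifold of infinite volume can come to having finite volume.

Let $X$ be a symmetric space of noncompact type and let $\Ga<\Isom(X)$ be discrete. By a \emph{subspace} of $X$ we mean a complete connected totally geodesic submanifold $P$ of positive dimension with no Euclidean de Rham factor. If $X$ has rank one, this amounts to $\dim P\ge2$. Write $\Ga_P$ for the stabilizer of $P$ in $\Ga$. The \emph{Cheeger constant} of $N=\Ga_P\bs P$ is
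\[
\Ch(N)=\inf\Bigl\{\frac{\int_N|\nabla f|}{\int_N f}\ :\ f\in C_c^\infty(N),\ f\ge0,\ f\ne0\Bigr\}.
\]
It is the best constant $c$ in the inequality $\vol(\partial U)\ge c\vol(U)$ for compact smooth domains $U\subset N$. It vanishes if $N$ has finite volume. The bottom of the $L^2$-spectrum of $N$ satisfies Cheeger's inequality $\lambda_0(N)\ge\Ch(N)^2/4$.

If $P$ has rank one, let $\delta_P$ be the exponential growth rate of the volume of balls in $P$. The \emph{critical exponent} $\delta(\La)$ of a discrete group $\La$ acting on $P$ is the exponential growth rate of its orbits. It is at most $\delta_P$, with equality for lattices.

When $\Isom(P)$ has property (T), all quotients of $P$ of infinite volume satisfy a uniform linear isoperimetric inequality \cite{Cor90,Leu03}. For real and complex hyperbolic spaces this is false, so a gap has to come from the ambient group $\Ga$. Solan \cite[Theorem 1.2]{Sol24a} found such a gap for geometrically finite subgroups of $\SL_2(\bC)$: the stabilizer of a plane is a lattice or has critical exponent at most $1-\eps_\Ga$. He later proved an analogue for Veech groups \cite{Sol24b}. For other recent work on geodesic submanifolds in infinite volume, see \cite{Mil26,CE26}.

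In \cite[\S1.5]{Sol24a}, Solan raised the problem of extending the gap to geometrically finite groups in more general Lie groups. Our first theorem does this for every group of rank one and for subspaces of every dimension.

\begin{thm}\label{thm:gf}
Let $X$ have rank one and let $\Ga<\Isom(X)$ be geometrically finite. There exists $\eps>0$ such that for every subspace $P\subset X$, either $\Ga_P\bs P$ has finite volume or $\Ch(\Ga_P\bs P)\ge\eps$.
\end{thm}

For lattices we need no assumption on the rank, and neither $\Ga$ nor $P$ has to be irreducible.

\begin{thm}\label{thm:lattice}
Let $X$ be any symmetric space of noncompact type and let $\Ga<\Isom(X)$ be a lattice. There exists $\eps>0$ such that for every subspace $P\subset X$, either $\Ga_P\bs P$ has finite volume or $\Ch(\Ga_P\bs P)\ge\eps$.
\end{thm}

In terms of critical exponents, the two theorems read as follows. Solan's theorem is the case $X=\bH^3$, $P=\bH^2$.

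\begin{cor}\label{cor:exp}
Let $\Ga$ be as in Theorem \ref{thm:gf} or Theorem \ref{thm:lattice}. There exists $\eps>0$ such that for every subspace $P$ of rank one, either $\Ga_P\bs P$ has finite volume or $\delta(\Ga_P)\le\delta_P-\eps$.
\end{cor}

Diagonal subspaces of products lead to intersections of lattices. By a theorem of Margulis \cite[Chapter IX]{Mar91}, the commensurator of a nonarithmetic lattice $\De$ of rank one is discrete. The next result shows that, off this discrete set, the critical exponent of $\De\cap g\De g^{-1}$ stays uniformly below the maximum. It applies in particular to Fuchsian groups.

\begin{thm}\label{thm:int}
Let $P$ be a symmetric space of noncompact type and rank one, and let $\De$ be a lattice in $H=\Isom(P)^\circ$.
\begin{enumerate}
\item For every lattice $\De'<H$ there exists $\eps>0$ such that for all $g\in H$, the group $\De\cap g\De'g^{-1}$ is a lattice or has critical exponent at most $\delta_P-\eps$.
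\item If $\De$ is nonarithmetic, there exists $\eps>0$ such that $\delta(\De\cap A)\le\delta_P-\eps$ for all arithmetic lattices $A<H$.
\end{enumerate}
\end{thm}

Bader, Fisher, Miller and Stover \cite{BFMS21,BFMS23} proved that a nonarithmetic real or complex hyperbolic manifold of finite volume has only finitely many maximal proper totally geodesic submanifolds of finite volume and dimension at least $2$. Theorem \ref{thm:gf} extends this to submanifolds with small boundary.

\begin{cor}\label{cor:pieces}
Let $M$ be a nonarithmetic real or complex hyperbolic manifold of finite volume. There exist $\eps>0$ and finitely many proper totally geodesic immersed submanifolds $M_1,\dots,M_r$ of finite volume with the following property. Every compact connected totally geodesic immersed submanifold $N$ with smooth boundary, $2\le\dim N<\dim M$ and $\vol(\partial N)<\eps\vol(N)$ lies in some $M_i$.
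\end{cor}

\begin{rem}\
\begin{enumerate}
\item Our constants are not effective. They cannot be independent of $\Ga$, by \cite[Theorem 1.3]{Sol24a}.
\item Euclidean factors must be excluded, as a nonclosed geodesic shows.
\item Finite generation cannot replace geometric finiteness. By \cite{Ago13}, some closed fibered hyperbolic $3$-manifold contains a closed immersed totally geodesic surface. The cover given by the fiber group contains an infinite cyclic cover of this surface, whose Cheeger constant is $0$.
\end{enumerate}
\end{rem}

\subsection{Discussion of the proofs}
Let $G=\Isom(X)^\circ$, and let $H<G$ be generated by the transvections along $P$. Suppose that the subspaces $g_nP$ have quotients of infinite volume whose Cheeger constants tend to $0$.

In rank one we follow the plan of \cite{BFMS21} and \cite{Sol24a}. We place probability measures $\mu_n$ on the corresponding orbits in $\Ga\bs G$ and show that they equidistribute. We then lift them to a projective bundle and contradict superrigidity. Solan uses Bowen--Margulis--Sullivan measures. He obtains invariance of the limit from their nearly maximal leafwise dimension, and controls its degeneration with Margulis functions.

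We take instead the measures whose densities almost realize the Cheeger constants. They satisfy $\|h_*\mu_n-\mu_n\|\to0$ in \emph{total variation} for all $h\in H$, a form of Reiter's condition for coamenability \cite{Eym72}. This property survives push-forward by arbitrary equivariant Borel maps, even maps that depend on $n$. Mass that escapes into a cusp or a funnel can therefore be pushed to the visual boundary. Mass that accumulates on a submanifold of finite volume can be pushed to a projective space, using the linearization of Dani and Margulis \cite{DM93}. In both cases the limit would be an $H$-invariant measure on a space that has none. This gives an analogue of the Mozes--Shah theorem \cite{MS95} for our measures, by one argument for all rank one spaces and all codimensions.

For reducible lattices more is needed, because the superrigidity theorems of \cite{BFMS21,BFMS23} do not treat the diagonal in a product. We handle that case by averaging boundary maps, in the manner of Margulis's superrigidity theorem for commensurators \cite[Chapter VII]{Mar91}. The limit measure plays the part of the commensurator.

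Section \ref{sec:asym} develops the general facts on almost invariant measures. Section \ref{sec:prelim} relates them to Cheeger constants and deals with arithmetic lattices. Theorem \ref{thm:gf} is proved in Section \ref{sec:rankone}. Intersections of lattices are studied in Section \ref{sec:int}, and the remaining results are proved in Section \ref{sec:general}.

\section{Asymptotically invariant measures}\label{sec:asym}

\subsection{General setup}
In this section $H$ is a nontrivial connected semisimple Lie group with finite center and no compact factors. The total variation norm of a measure is written $\|\cdot\|$. Representations are finite dimensional, and $V^H$ is the space of $H$-fixed vectors in $V$.

\begin{defi}
A bounded sequence of measures $\mu_n$ on Borel $H$-spaces $Y_n$ is \emph{asymptotically invariant} if $\|h_*\mu_n-\mu_n\|\to0$ for every $h\in H$. A sequence of discrete subgroups $\La_n<H$ is \emph{almost coamenable} if the spaces $\La_n\bs H$ carry an asymptotically invariant sequence of probability measures.
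\end{defi}

Equivariant Borel maps, and more generally equivariant probability kernels, do not increase total variation. Hence they preserve asymptotic invariance. For a continuous action on a fixed locally compact space, weak limits of an asymptotically invariant sequence are invariant.

\begin{lem}\label{lem:perm}
If $(\La_n)$ is almost coamenable in $H$, then so are
\begin{enumerate}
\item any sequence of finite index subgroups $\La_n'<\La_n$;
\item the images of the $\La_n$ under any sequence of automorphisms of $H$;
\item any sequence of discrete subgroups $\La_n'\supset p(\La_n)$ of a nontrivial quotient $p:H\to H'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), distribute mass equally on the fibers of $\La_n'\bs H\to\La_n\bs H$. For (2), conjugation does not change the $H$-space $\La_n\bs H$, and $H$ has finitely many outer automorphism classes. For (3), push forward by $p$.
\end{proof}

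\subsection{A quantitative form of Borel density}
We start from Furstenberg's proof of the Borel density theorem \cite{Fur76}.

\begin{lem}\label{lem:furst}
Let a group $\De$ act linearly on a vector space $W$ over a local field. Suppose that $W=W^\De\oplus W_1\oplus\dots\oplus W_r$, where $\De$ acts on each $W_i$ through an unbounded strongly irreducible subgroup of $\SL(W_i)$. Then every $\De$-invariant probability measure on $\bP(W)$ is carried by $\bP(W^\De)$.
\end{lem}
\begin{proof}
Otherwise, projection gives a nonzero finite invariant measure on some $\bP(W_i)$. By Furstenberg's lemma \cite[Corollary 3.2.2]{Zim84}, its stabilizer in $\PGL(W_i)$ is compact or has a finite index subgroup preserving a proper nonzero linear subspace. Both are excluded.
\end{proof}

\begin{lem}\label{lem:gap}
Let $V$ be a real representation of $H$. There exist a finite set $F\subset H$ and $\kappa>0$ such that
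\[
\sum_{h\in F}\|h_*m-m\|\ge\kappa\|m\|
\]
for every finite positive measure $m$ on $\bP(V)\smallsetminus\bP(V^H)$, or on $V\smallsetminus V^H$.
\end{lem}
\begin{proof}
Both spaces map equivariantly to the compact space $\bP(V/V^H)$. If the lemma fails, this space carries probability measures $m_n$ with $\|h_*m_n-m_n\|\to0$ for all $h$ in a countable dense subset of $H$. A weak limit is $H$-invariant. But $V/V^H$ is a sum of nontrivial irreducible representations. They are strongly irreducible since $H$ is connected, and unbounded since $H$ has no compact factors. This contradicts Lemma \ref{lem:furst}.
\end{proof}

The next statement is the version for sequences of the known Zariski density of coamenable subgroups; compare \cite{IN96}.

\begin{cor}\label{cor:dense}
If $H$ has trivial center and $(\La_n)$ is almost coamenable, then $\La_n$ is Zariski dense in $H$ for all large $n$.
\end{cor}
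\begin{proof}
Fix a real representation $V$, and suppose that $\La_n$ fixes $y_n\in\bP(V)$. Push the measures forward by $\La_nh\mapsto h^{-1}y_n$. Lemma \ref{lem:gap} shows that $y_n\in\bP(V^H)$ for all large $n$.

Let $\mathfrak l_n\subset\fh$ be the Lie algebra of the Zariski closure of $\La_n$. Applied to the line that $\mathfrak l_n$ defines in the exterior algebra of $\fh$, this observation shows that $\mathfrak l_n$ is an ideal for large $n$. If it is a proper ideal, then $\La_n$ has finite image in some simple factor of $H$. Thus $\La_n$ fixes a positive definite quadratic form on the Lie algebra of that factor. Such a form is not $H$-fixed, so this happens for only finitely many $n$.
\end{proof}

\subsection{Limits on homogeneous spaces}
Let $H$ be a closed subgroup of a connected Lie group $G$, let $\Ga<G$ be discrete, and let $H$ act on $\Ga\bs G$ on the right. The following proposition shows that no mass accumulates on a linearized singular set.

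\begin{prop}\label{prop:avoid}
Let $V$ be a real representation of $G$, and let $D\subset V$ be a $\Ga$-invariant set whose bounded subsets are finite. Put
\[
Z=\{\Ga g\ :\ g^{-1}D\cap V^H\ne\varnothing\}.
\]
Let $(\mu_n)$ be an asymptotically invariant sequence of probability measures on $\Ga\bs G$ that converges weakly to a probability measure $\mu$. If $\mu_n(Z)=0$ for all large $n$, then $\mu(Z)=0$.
\end{prop}
\begin{proof}
Write $V=V^H\oplus V'$ with $V'$ invariant under $H$, and $v=v_0+v'$ accordingly. Take $F$ and $\kappa$ from Lemma \ref{lem:gap}. Let $C\ge1$ bound the operator norms of $h^{\pm1}$ on $V'$ for $h\in F$. Fix $R>0$, and for $\eta>0$ set
\[
B_\eta=\{|v_0|<R,\ |v'|<\eta\},\qquad \Sigma_\eta=\{|v_0|\le R,\ \eta/C\le|v'|\le C\eta\}.
\]
For $x=\Ga g$ let $D_x=g^{-1}D$, so that $D_{xh}=h^{-1}D_x$. Define
\[
O_\eta=\{x:D_x\cap B_\eta\ne\varnothing\},\qquad E_\eta=\{x:D_x\cap\Sigma_\eta\ne\varnothing\}.
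\]
The set $O_\eta$ is open. The set $E_\eta$ is closed, since $\Sigma_\eta$ is compact and bounded subsets of $D$ are finite.

Let $m_x$ be the uniform probability measure on $D_x\cap B_\eta$ if $x\in O_\eta$, and $m_x=0$ otherwise. Put $m_n=\int m_x\,d\mu_n(x)$. Then $\|m_n\|=\mu_n(O_\eta)$, and $m_n(V^H)=0$ for large $n$. If $x\notin E_\eta$ and $h\in F$, a vector $v\in D_x$ lies in $B_\eta$ exactly when $h^{-1}v$ does. So $m_{xh}=h^{-1}_*m_x$ for such $x$, and
\[
\|h_*m_n-m_n\|\le2\mu_n(E_\eta)+\|h_*\mu_n-\mu_n\|\qquad(h\in F).
\]
Lemma \ref{lem:gap} and weak convergence now give
\begin{equation}\label{eq:shell}
\kappa\,\mu(O_\eta)\le2|F|\,\mu(E_\eta).
\end{equation}
For fixed $x$, only finitely many $v\in D_x$ satisfy $|v_0|\le R$ and $0<|v'|\le1$. Hence $x\notin E_\eta$ for all small $\eta$, and $\mu(E_\eta)\to0$ as $\eta\to0$. Every $O_\eta$ contains the set of $x$ for which $D_x$ has an $H$-fixed vector of norm less than $R$. This set is null by \eqref{eq:shell}. Let $R\to\infty$.
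\end{proof}

We lift measures to flat bundles as in \cite[\S3.3]{BFMS21}. Let $S<G$ be a closed subgroup containing $H$. Let $g_n\in G$ and $\La_n<g_n^{-1}\Ga g_n\cap S$. Suppose that $(\tilde\mu_n)$ is an asymptotically invariant sequence of probability measures on the spaces $\La_n\bs S$. Let $\mu_n$ be the image of $\tilde\mu_n$ under $\La_ns\mapsto\Ga g_ns$.

\begin{lem}\label{lem:lift}
Assume that $\mu_n$ converges weakly to a probability measure $\mu$. Let $\Ga$ act by homeomorphisms on a compact metric space $Y$. If each $g_n\La_ng_n^{-1}$ preserves a probability measure $\omega_n$ on $Y$, then $\Ga\bs(G\times Y)$ carries an $H$-invariant probability measure that projects to $\mu$.
\end{lem}
\begin{proof}
The image of $\omega_n$ under $y\mapsto\Ga(g_ns,y)$ depends only on $\La_ns$. This defines an $H$-equivariant probability kernel. Integrating it against $\tilde\mu_n$ gives an asymptotically invariant sequence of lifts of the $\mu_n$. These lifts are tight because $Y$ is compact. Take a weak limit.
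\end{proof}

\section{Preliminaries for the lower bound}\label{sec:prelim}
From here on $G=\Isom(X)^\circ$. Passing to a finite cover preserves infinite volume and does not increase the Cheeger constant. We may therefore replace $\Ga$ by a finite index subgroup, and we assume that $\Ga<G$.

\subsection{Subspaces}
For a subspace $P$, let $H_P<G$ be generated by the transvections along the geodesics of $P$. It is a closed connected semisimple group without compact factors, and it maps onto $\Isom(P)^\circ$ with finite kernel. The pointwise stabilizer $C_P<G$ of $P$ is compact and commutes with $H_P$. The group $S_P=H_PC_P$ has finite index in the stabilizer of $P$, and $S_P/C_P=\Isom(P)^\circ$. We write
\[
\Ga^P=\text{the image of $\Ga\cap S_P$ in }\Isom(P)^\circ.
\]
This group is discrete. Call $P$ \emph{periodic} if $\Ga^P$ is a lattice, that is, if $\Ga_P\bs P$ has finite volume.

There are only finitely many $G$-orbits of subspaces. Indeed, the groups $H_P$ fall into finitely many conjugacy classes \cite{Ric67}. Two subspaces with the same group are orbits of that group, hence parallel. The transvection along a common perpendicular then maps one onto the other.

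\subsection{Correspondence with measures}

\begin{lem}\label{lem:cheeger}
If $\La_n<\Isom(P)^\circ$ are discrete and $\Ch(\La_n\bs P)\to0$, then $(\La_n)$ is almost coamenable.
\end{lem}
\begin{proof}
Choose test functions $f_n$ with $\int|\nabla f_n|/\int f_n\to0$. Fix $o\in P$ and put $\varphi_n(\La_nh)=f_n(ho)$. Let $Y$ be in the Lie algebra of $\Isom(P)^\circ$. The curve $t\mapsto h\exp(tY)o$ has constant speed $c_Y$, independent of $h$. Integrating over $\La_n\bs\Isom(P)^\circ$ with respect to the invariant measure gives
\[
\int|\varphi_n(h\exp Y)-\varphi_n(h)|\,dh\le c_Y\int|\nabla f_n|(ho)\,dh.
\]
The invariant measure projects to a multiple of the volume on $\La_n\bs P$. So the probability measures with densities proportional to $\varphi_n$ are asymptotically invariant under each $\exp Y$, hence under the whole group.
\end{proof}

\begin{defi}
A sequence of subspaces $P_n=g_nP$, with $g_n\in G$, is \emph{nearly periodic} if the groups $(g_n^{-1}\Ga g_n)^P$ are almost coamenable in $\Isom(P)^\circ$.
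\end{defi}

By Lemma \ref{lem:perm}, this does not depend on the choice of the $g_n$, and it passes to finite index subgroups of $\Ga$. By Lemma \ref{lem:cheeger} and the finiteness of the number of $G$-orbits, Theorems \ref{thm:gf} and \ref{thm:lattice} follow once we prove, for the groups in question, that
\begin{equation}\label{eq:goal}
\text{every nearly periodic sequence has a periodic term.}
\end{equation}

Given a nearly periodic sequence, put $\La_n=g_n^{-1}\Ga g_n\cap S_P$. Lift the asymptotically invariant measures on $\La_n\bs S_P/C_P$ to $C_P$-invariant measures $\tilde\mu_n$ on $\La_n\bs S_P$. These are asymptotically invariant under $H_P$, which commutes with $C_P$. We call their images $\mu_n$ under $\La_ns\mapsto\Ga g_ns$ the \emph{associated measures} on $\Ga\bs G$.

\subsection{Arithmetic lattices}
A lattice $\Ga<G$, possibly reducible, is \emph{arithmetic} if it is commensurable with $p(\mathbf M(\bZ)\cap\mathbf M(\bR)^\circ)$. Here $\mathbf M$ is a semisimple $\bQ$-group and $p:\mathbf M(\bR)^\circ\to G$ is a continuous surjective homomorphism with compact kernel. A product of lattices is arithmetic exactly when its factors are. An irreducible lattice is arithmetic unless $X$ is a real or complex hyperbolic space \cite{Mar91,Cor92,GS92}. The following fact is well known.

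\begin{lem}\label{lem:arith}
If $\Ga$ is an arithmetic lattice and $\Ga^P$ is Zariski dense, then $\Ga^P$ is an arithmetic lattice in $\Isom(P)^\circ$.
\end{lem}
\begin{proof}
Let $\mathbf L$ be the identity component of the Zariski closure of $\mathbf M(\bZ)\cap p^{-1}(S_P)$. It is defined over $\bQ$. The group $p^{-1}(S_P)$ is the product of a connected semisimple group and a compact group, so it has finite index in its real Zariski closure. Thus $\mathbf L(\bR)^\circ\subset p^{-1}(S_P)$. The induced map $\mathbf L(\bR)^\circ\to\Isom(P)^\circ$ is algebraic and has compact kernel. Its image is Zariski dense, so it is onto. Hence $\mathbf L$ is reductive, and its derived group gives an arithmetic lattice in $\Isom(P)^\circ$ by \cite{BH62}. A finite index subgroup of this lattice lies in the discrete group $\Ga^P$.
\end{proof}

\section{Lower bound for Cheeger constants in rank one}\label{sec:rankone}
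In this section $X$ has rank one, $\Ga$ is geometrically finite, $P$ is a subspace and $H=H_P$. Fix $o\in X$. For elementary $\Ga$ there are no nearly periodic sequences, by Corollary \ref{cor:dense}. So we assume that $\Ga$ is nonelementary.

We use geometric finiteness in the following form; see \cite{Bow95}. Let $f_1$ be the distance to the closed convex hull $\mathcal C$ of the limit set. There is a $\Ga$-invariant family of disjoint open horoballs such that, if $f_2$ is the distance to the complement of their union, then $\{f_1\le R,\ f_2\le R\}$ is compact modulo $\Ga$ for every $R$. This includes lattices, for which $f_1=0$.

\subsection{Constructing the limit measure}

\begin{lem}\label{lem:tight}
Every asymptotically invariant sequence of probability measures $\mu_n$ on $\Ga\bs G$ is tight.
\end{lem}
\begin{proof}
View $f_1$ and $f_2$ as functions on $\Ga\bs G$ through $\Ga g\mapsto\Ga go$. They satisfy $|f_i(xh)-f_i(x)|\le d(o,ho)$. Suppose that the sequence is not tight. After passing to a subsequence, there are $f\in\{f_1,f_2\}$ and $c>0$ with $\mu_n\{f>n^2+n\}\ge c$ for all $n$. One of the strips $\{jn<f\le(j+1)n\}$, $1\le j\le n$, has $\mu_n$-measure at most $1/n$. For that $j$ let $R_n=(j+\frac12)n$, and let $\mu_n'$ be the restriction of $\mu_n$ to $\{f>R_n\}$. Then $\|\mu'_n\|\ge c$ and
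\[
\|h_*\mu_n'-\mu_n'\|\le\|h_*\mu_n-\mu_n\|+\mu_n\{|f-R_n|\le d(o,ho)\}\longrightarrow0.
\]

For $z\in X$ with $f(z)>0$ define $\xi(z)\in\overline X=X\cup\partial X$ as follows. If $f=f_1$, it is the point of $\mathcal C$ nearest to $z$. If $f=f_2$, it is the center of the horoball containing $z$. Put $\phi(\Ga g)=g^{-1}\xi(go)$.

Fix $h\in H$ and a metric on the compact space $\overline X$. The distance between $\phi(xh)$ and $h^{-1}\phi(x)$ tends to $0$ uniformly as $f(x)\to\infty$. Indeed, if $f=f_2$, the two points agree once $f(x)>d(o,ho)$. If $f=f_1$, they lie in $X$ within distance $d(o,ho)$ of each other, because the projection to $\mathcal C$ is $1$-Lipschitz, while $d(o,\phi(xh))=f(xh)\to\infty$.

It follows that any weak limit of $\phi_*\mu_n'$ is a nonzero finite $H$-invariant measure on $\overline X$. A finite measure invariant under a nontrivial transvection is carried by the endpoints of its axis. Since $P$ contains two geodesics with no common endpoint, this is a contradiction.
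\end{proof}

For a subspace $Q$, let $w_Q\in\End(\fg)$ be the projection onto the Lie algebra of $H_Q$ that is orthogonal for the Killing form. The group $G$ acts on $\End(\fg)$ by conjugation, and $gw_Q=w_{gQ}$. The vector $w_Q$ determines $Q$, since $\partial Q$ is the limit set of $H_Q$. For the same reason,
\begin{equation}\label{eq:fixed}
w_Q\text{ is $H$-fixed}\iff H\text{ preserves }Q\iff P\subset Q.
\end{equation}

\begin{lem}\label{lem:periodic}
There are at most countably many periodic subspaces. If $Q$ is periodic, then only finitely many $\Ga$-translates of $Q$ meet a given compact set, and bounded subsets of $\Ga w_Q$ are finite.
\end{lem}
\begin{proof}
A periodic $Q$ is the smallest complete totally geodesic submanifold containing the axes of the loxodromic elements of $\Ga\cap S_Q$. By dimension, finitely many of these axes suffice. This proves countability.

Suppose that the distinct translates $\ga_iQ$ meet a fixed ball, and choose $z_i\in Q$ with $\ga_iz_i$ in this ball. The number of elements of $\Ga$ that move $z_i$ by at most $2$ is bounded. Hence the unit balls of $Q$ around the $z_i$ project to sets of volume bounded below in $\Ga^Q\bs Q$. This space has finite volume, so the images of the $z_i$ stay in a compact set. After multiplying $\ga_i$ on the right by elements of $\Ga\cap S_Q$, the $z_i$ are bounded. Then the $\ga_i$ lie in a finite set, a contradiction.

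It remains to see that $|w_{Q'}|\to\infty$ as $t=d(o,Q')\to\infty$, for $Q'\in GQ$. Use the norm given by the Cartan involution $\theta$ at $o$. Write $Q'=\exp(tY)Q''$, where $o\in Q''$ and $Y$ is a unit infinitesimal transvection at $o$ normal to $Q''$. The operator $Y$ on $\End(\fg)$ is self-adjoint. Let $w_\lambda$ be the components of $w=w_{Q''}$ in its eigenspaces. Since $\theta$ fixes $w$ and sends $Y$ to $-Y$, we have $|w_\lambda|=|w_{-\lambda}|$. Therefore
\[
|w_{Q'}|^2=\sum_\lambda\cosh(2t\lambda)|w_\lambda|^2\ge2t^2|Yw|^2.
\]
Here $Yw\ne0$, because $\exp(Y)$ does not preserve $Q''$. The pairs $(Q'',Y)$ range over a compact set, so $|Yw|$ is bounded below.
\end{proof}

\begin{prop}\label{prop:equi}
Let $P_n=g_nP$ be nearly periodic. Suppose that for each periodic $Q\ne X$, only finitely many $n$ have $P_n$ contained in a $\Ga$-translate of $Q$. Then $\Ga$ is a lattice, and the associated measures converge to the Haar probability measure on $\Ga\bs G$.
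\end{prop}
\begin{proof}
Let $\mu$ be the weak limit of a subsequence of the associated measures $\mu_n$. By Lemma \ref{lem:tight}, it is an $H$-invariant probability measure. For periodic $Q\ne X$ put
\[
Z_Q=\{\Ga g\ :\ gP\subset\ga Q\text{ for some }\ga\in\Ga\}.
\]
By hypothesis, $\mu_n(Z_Q)=0$ for large $n$. By \eqref{eq:fixed} and Lemma \ref{lem:periodic}, Proposition \ref{prop:avoid} applies with $D=\Ga w_Q$ and $Z=Z_Q$. So the countable union of all the $Z_Q$ is $\mu$-null.

By Ratner's theorem \cite{Rat91}, each $H$-ergodic component of $\mu$ is the $L$-invariant probability measure on an orbit $\Ga gL$, for a closed connected group $L\supset H$. The solvable radical of $L$ is compact. Otherwise it would have exactly one or two fixed points in $\partial X$, and $H$ would fix them. Thus $L$ is the product of a compact normal subgroup and a normal semisimple subgroup $L_1$ without compact factors.

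By the Karpelevich--Mostow theorem \cite{Mos55}, $L_1=H_{Q_0}$ for a subspace $Q_0$. The group $L$ preserves $Q_0$, so $H_{Q_0}\subset L\subset S_{Q_0}$, and $P\subset Q_0$ by \eqref{eq:fixed}. Hence $Q=gQ_0$ is periodic. If $Q\ne X$, then $\Ga gL\subset Z_Q$. So almost every component has $Q=X$, that is, $L=G$.
\end{proof}

\subsection{Superrigidity and the proof of Theorem \ref{thm:gf}}
Let $X$ be a real or complex hyperbolic space of real dimension at least $3$, and let $\Ga<G$ be a lattice. Its adjoint trace field $\ell\subset\bR$ is a number field. After passing to a finite index subgroup, there is a connected adjoint $\ell$-group $\mathbf G$ with $\mathbf G(\bR)^\circ=G$ and $\Ga\subset\mathbf G(\ell)$; see \cite{Vin71} and \cite[\S2]{BFMS21}.

\begin{thm}[\cite{BFMS21,BFMS23}]\label{thm:BFMS}
If $\Ga$ is nonarithmetic, then $\ell$ has a completion $k$ with the following property. For every faithful irreducible $k$-representation $V$ of $\mathbf G$ and every subspace $P\ne X$, no $H_P$-invariant probability measure on $\Ga\bs(G\times\bP(V))$ projects to the Haar measure on $\Ga\bs G$.
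\end{thm}

We indicate how this is contained in the cited papers. Nonarithmeticity gives a completion $k$ for which $\Ga\to\mathbf G(k)$ is unbounded and has no continuous extension to $G$ \cite[\S3.2]{BFMS21}. If a measure as above existed, it could be taken ergodic, since the Haar measure is $H_P$-ergodic. Then \cite[Theorem 1.6]{BFMS21} or \cite[Theorem 1.3]{BFMS23} would produce an extension. The hypotheses of these theorems on the pair $(k,\mathbf G)$ are verified in \cite[\S3.4]{BFMS21} and in the proof of \cite[Theorem 1.1]{BFMS23}.

The next proposition contains \eqref{eq:goal}, together with information needed in Section \ref{sec:general}.

\begin{prop}\label{prop:rankone}
Every nearly periodic sequence $(P_n)$ has a subsequence of periodic subspaces such that either all the lattices $\Ga^{P_n}$ are arithmetic, or all the $P_n$ lie in one $\Ga$-orbit.
\end{prop}
\begin{proof}
We use induction on $\dim X$. Suppose first that infinitely many $P_n$ lie in $\Ga$-translates of a periodic $Q\ne X$. Translating by $\Ga$ and passing to a subsequence, we may assume that the $P_n$ lie in $Q$ and in a single $\Isom(Q)^\circ$-orbit. The stabilizer of $P_n$ in $\Ga$ permutes the $\Ga$-translates of $Q$ that contain $P_n$. There are finitely many of these, by Lemma \ref{lem:periodic}. So $(\Ga^Q)^{P_n}$ has finite index in $\Ga^{P_n}$. By Lemma \ref{lem:perm}, the sequence is nearly periodic for the lattice $\Ga^Q$, and the induction hypothesis applies.

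Otherwise, Proposition \ref{prop:equi} shows that $\Ga$ is a lattice. If $P_n=X$, we are done. If $\Ga$ is arithmetic, we are done by Corollary \ref{cor:dense} and Lemma \ref{lem:arith}. We show that the remaining case, where $P_n\ne X$ and $\Ga$ is nonarithmetic, does not occur.

Pass to a finite index subgroup as before Theorem \ref{thm:BFMS}, and let $k$ be given by that theorem. The hypotheses of Proposition \ref{prop:equi} still hold, so the associated measures converge to the Haar measure. Let $\mathbf J_n<\mathbf G$ be the Zariski closure of $\Ga\cap S_{P_n}$, and let $\mathfrak j_n$ be its Lie algebra, which is defined over $\ell$. It is a proper subalgebra, and it is nonzero for large $n$ by Corollary \ref{cor:dense}. As $\fg$ is simple, $\mathfrak j_n$ is not an ideal.

Fix a decomposition of the exterior algebra of $\operatorname{Lie}(\mathbf G)\otimes_\ell k$ into irreducible $k$-representations. The line defined by $\mathfrak j_n$ has nonzero projection to some nontrivial summand $V$. The projected line is fixed by $\mathbf J_n$. Along a subsequence, $V$ is independent of $n$.

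We check that $V$ is faithful. This is automatic if the adjoint group $\mathbf G$ is absolutely simple. Otherwise $X=\bH^3$, and $\mathbf G=\PGL_2\times\PGL_2$ over $\bar k$. By Corollary \ref{cor:dense}, $\mathfrak j_n$ is then a form of $\mathfrak{sl}_2$. Since it is not an ideal, it maps onto each factor. If $V$ factored through one factor, the line fixed by $\mathbf J_n$ would be fixed by $\mathbf G$, which is impossible.

Lemma \ref{lem:lift}, with $Y=\bP(V)$ and the Dirac masses at these lines, now contradicts Theorem \ref{thm:BFMS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gf}]
Proposition \ref{prop:rankone} implies \eqref{eq:goal}.
\end{proof}

\section{Intersections of rank one lattices}\label{sec:int}
In this section $P$ is a real or complex hyperbolic space, $H=\Isom(P)^\circ$, and $\De<H$ is a nonarithmetic lattice. The case $P=\bH^2$ is included, so traces may be transcendental.

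\subsection{An unbounded Galois conjugate}
Let $\fh_\bC=\fh=\mathfrak{sl}_2(\bC)$ if $P=\bH^3$, and $\fh_\bC=\fh\otimes\bC$ otherwise. This is a simple complex Lie algebra. A Chevalley basis realizes its adjoint group as a split $\bQ$-group $\mathbf H<\SL_N$, and we view $H$ inside $\mathbf H(\bC)$. Zariski dense subgroups of $H$ are Zariski dense in $\mathbf H$.

We use the standard trace criterion for arithmeticity; see \cite{Tak75}, \cite[Chapter 8]{MR03} and \cite[\S12.2]{DeM86}. A lattice $A<H$ is arithmetic if and only if both of the following hold:
\begin{enumerate}
\item[(A1)] $\tr(A)$ consists of algebraic integers;
\item[(A2)] for each field automorphism $\sigma$ of $\bC$, the function $\sigma\circ\tr$ on $A$ is bounded, or equals $\tr$, or equals $\overline{\tr}$.
\end{enumerate}

\begin{lem}\label{lem:sigma}
There is a field isomorphism $\sigma:\bC\to\Omega$, with $\Omega=\bC$ or $\Omega=\overline{\bQ}_p$ for some $p$, such that
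\begin{enumerate}
\item for some $\ga_0\in\De$, the matrix $\sigma(\ga_0)$ has an eigenvalue of absolute value greater than $1$;
\item if $\Omega=\bC$, then $\sigma\circ\tr$ differs on $\De$ from both $\tr$ and $\overline{\tr}$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that some $t=\tr\ga_0$ is not an algebraic integer. Then $\bQ(t)$ embeds in some $\overline{\bQ}_p$ so that $|t|>1$. Extend this embedding to an isomorphism from $\bC$ using transcendence bases. If there is no such $\ga_0$, take an automorphism $\sigma$ for which (A2) fails.
\end{proof}

Fix such a $\sigma$. It maps each finitely generated subgroup of $H$, and so each lattice, into $\mathbf H(k)$ for some local field $k\subset\Omega$. We take $k=\bC$ if $\Omega=\bC$. The group $\sigma(\De)$ is unbounded and Zariski dense. Hence it acts on every nontrivial irreducible representation of $\mathbf H$ through an unbounded strongly irreducible group.

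\subsection{Intersections with arithmetic lattices}

\begin{prop}\label{prop:subarith}
If $A_n<H$ are arithmetic lattices, then the groups $\La_n=\De\cap A_n$ are not almost coamenable.
\end{prop}
\begin{proof}
Suppose that they are. Apply Lemmas \ref{lem:tight} and \ref{lem:lift} with $G=S=H$, $\Ga=\De$ and $g_n=e$. An $H$-invariant probability measure on $\De\bs(H\times Y)$ lifts to the product of Haar measure and a finite $\De$-invariant measure on $Y$. We conclude:
\begin{itemize}
\item[($*$)] if infinitely many $\La_n$ preserve a probability measure on a compact metric $\De$-space $Y$, then so does $\De$.
\end{itemize}
By Corollary \ref{cor:dense}, we may assume that each $\La_n$ is Zariski dense in $\mathbf H$. It then spans the algebra of $N\times N$ matrices, by Burnside's theorem.

Suppose that $\sigma(\tr\La_n)$ is bounded for infinitely many $n$. For these $n$ the group $\sigma(\La_n)$ is bounded, since the trace form is nondegenerate. So it preserves a probability measure on $\bP(k^N)$. By ($*$), so does $\sigma(\De)$, contrary to Lemma \ref{lem:furst}.

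Otherwise, (A1) and (A2) for $A_n$ show that $\Omega=\bC$ and that $\sigma\circ\tr=\iota\circ\tr$ on $\La_n$ for infinitely many $n$. Here $\iota$ is the identity or complex conjugation. The irreducible representations $\sigma$ and $\iota$ of $\La_n$ have the same character, so they are equivalent. Thus $\La_n$ fixes a point of $Y=\bP(\End(\bC^N))$ for the action $\ga\cdot T=\sigma(\ga)T\iota(\ga)^{-1}$. By ($*$), $\De$ preserves a probability measure on $Y$.

The Zariski closure of $(\sigma,\iota)(\De)$ in $\mathbf H\times\mathbf H$ maps onto both factors. So it is the whole product or the graph of an automorphism. Automorphisms of $\mathbf H$ preserve the adjoint trace, so Lemma \ref{lem:sigma}(2) excludes a graph. Hence $\De$ acts on $\End(\bC^N)$ through an unbounded strongly irreducible group. This again contradicts Lemma \ref{lem:furst}.
\end{proof}

\subsection{Boundary maps}
Let $\De'<H$ be a second lattice, and choose $k$ so that $\mathbf H(k)$ contains $\sigma(\De)$ and $\sigma(\De')$. Let $r$ be the number of eigenvalues of $\sigma(\ga_0)$ of maximal absolute value, counted with multiplicity. On $\bigwedge^rk^N$ the element $\sigma(\ga_0)$ is proximal: it has a unique and simple eigenvalue of maximal absolute value. This absolute value exceeds $1$. Let $(\tau,V)$ be the irreducible summand in which this eigenvalue occurs. It is nontrivial. Put
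\[
\rho=\tau\circ\sigma:H\to\SL(V\otimes_k\Omega).
\]
This is a homomorphism of abstract groups. It maps $\De$ and $\De'$ into $\SL(V)$, and $\rho(\De)$ is strongly irreducible and contains a proximal element.

Give $\partial P$ a rotation invariant probability measure. We identify points of $\bP(V)$ with their Dirac masses in $\Prob(\bP(V))$.

\begin{lem}\label{lem:boundary}
There is a measurable $\De'$-equivariant map $\beta':\partial P\to\Prob(\bP(V))$. Up to null sets, there is exactly one measurable $\De$-equivariant map $\beta:\partial P\to\Prob(\bP(V))$. It takes values in $\bP(V)$, and $\beta^{-1}(\bP(W))$ is null for every proper linear subspace $W\subset V$.
\end{lem}
\begin{proof}
This is classical. Existence follows from amenability of the boundary action \cite[\S4.3]{Zim84}. By Furstenberg's discretization (\cite{Fur71}, \cite[Chapter VI]{Mar91}), $\partial P$ with its measure is a boundary of a random walk on $\De$ with full support. For any equivariant $\beta$, the measure $\int\beta(\xi)\,d\xi$ is stationary. By martingale convergence, its limit measure along almost every path is $\beta(\xi)$, where $\xi$ is the endpoint of the path. On the other hand, $\bP(V)$ has a unique stationary measure, which gives no mass to proper linear subspaces and whose limit measures are Dirac masses \cite[Lemma 4.6 and Proposition 4.7]{BQ16}.
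\end{proof}

\begin{lem}\label{lem:R}
The set
\[
R=\{h\in H\ :\ \beta\circ h=T\circ\beta\text{ a.e. for some }T\in\PGL(V)\}
\]
is a discrete subgroup of $H$ containing $\De$.
\end{lem}
\begin{proof}
Clearly $R$ is a group containing $\De$. If $T$ fixes $\beta(\xi)$ for almost every $\xi$, then $\beta$ takes values in the eigenspaces of $T$, so $T$ is trivial. Thus $T=T_h$ is determined by $h$, and $h\mapsto T_h$ is a homomorphism.

Let $h_j\in R$ converge to $h\in H$. Along a subsequence, representatives of $T_{h_j}$ of norm one converge to some $T\ne0$ in $\End(V)$. Almost every $\beta(\xi)$ lies outside $\bP(\ker T)$, and $\beta\circ h_j\to\beta\circ h$ in measure. So $\beta\circ h=T\circ\beta$ almost everywhere. Then $\beta$ takes values in $\bP(TV)$, and $T$ is invertible. Hence $R$ is closed and $h\mapsto T_h$ is continuous.

By Borel density the Lie algebra of $R$ is an ideal, so $R$ is discrete or $R=H$. Suppose that $R=H$. As $H$ is connected and $h\mapsto T_h$ is nontrivial, $k=\bC$. The representation $\tau$ embeds $\mathbf H(\bC)$ in $\PGL(V)$. Its image contains $T_\ga$ for $\ga\in\De$, hence every $T_h$ by Borel density. So $\sigma|_\De$ extends to a continuous homomorphism $\psi:H\to\mathbf H(\bC)$.

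If $P\ne\bH^3$, the complexification of $d\psi$ is an automorphism of $\fh_\bC$, and $\tr\circ\psi=\tr$. If $P=\bH^3$, then $d\psi$ is a complex linear or antilinear automorphism of $\mathfrak{sl}_2(\bC)$, and $\tr\circ\psi$ is $\tr$ or $\overline{\tr}$. Each case contradicts Lemma \ref{lem:sigma}(2).
\end{proof}

\subsection{Intersections with conjugates of a fixed lattice}

\begin{prop}\label{prop:two}
If $g_n\in H$ and the groups $\La_n=\De\cap g_n\De'g_n^{-1}$ are almost coamenable, then $\La_n$ is a lattice for infinitely many $n$.
\end{prop}
\begin{proof}
Take $G=H\times H$ and $\Ga=\De\times\De'$, and embed $S=H$ diagonally. The stabilizer of the point $\Ga(e,g_n^{-1})$ is $\La_n$. So the $H$-orbits of these points carry asymptotically invariant probability measures $\mu_n$. Both marginals are tight by Lemma \ref{lem:tight}. Passing to a subsequence, let $\mu_n\to\mu$ weakly, with $\mu$ a probability measure.

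Let $\Ga$ act on $Y=\bP(\End(V))$ by $(\ga,\ga')T=\rho(\ga)T\rho(\ga')^{-1}$. The linear equations
\[
\rho(\lambda)T=T\rho(g_n^{-1}\lambda g_n)\qquad(\lambda\in\La_n)
\]
have coefficients in $k$ and the solution $\rho(g_n)$ over $\Omega$. So they have a nonzero solution over $k$. Lemma \ref{lem:lift} gives an $H$-invariant probability measure $\nu$ on $\Ga\bs(H\times H\times Y)$ that projects to $\mu$.

Lift $\nu$ to $H\times H\times Y$, and replace the coordinates $(h_1,h_2,T)$ by $(h_1,h,T)$, where $h=h_1h_2^{-1}$. The group $H$ now acts only on $h_1$. So the lift is the product of Haar measure in $h_1$ and a Radon measure on $H\times Y$. The latter is invariant under the maps
\[
(h,T)\mapsto(\ga h\ga'^{-1},\rho(\ga)T\rho(\ga')^{-1}),\qquad(\ga,\ga')\in\Ga.
\]
A fundamental domain for $\Ga$ is obtained by restricting $h_1$ to one for $\De\bs H$ and $h$ to one for $H/\De'$. Since $\nu$ is finite, we obtain after normalization a $\De$-invariant probability measure $m$ on $\Xi=(H\times Y)/\De'$.

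\medskip
\noindent\textbf{Claim.} For $m$-almost every $[h,T]$, the element $h$ belongs to
\[
E=\{h\in H\ :\ \beta(h\xi)=T'_*\beta'(\xi)\text{ for a.e. }\xi,\text{ for some }T'\in\PGL(V)\}.
\]

\begin{proof}[Proof of Claim]
The map $[h,T]\mapsto TV$ is well defined and $\De$-equivariant. Apply Lemma \ref{lem:furst} to the exterior powers of $V$. It shows that $TV$ is almost surely $\mathbf H$-invariant, so $T$ is almost surely invertible.

Take $\beta'$ Borel and strictly equivariant on a $\De'$-invariant conull set. Then $T_*\beta'(h^{-1}\xi)$ is well defined almost everywhere on $\Xi\times\partial P$. Because $m$ is $\De$-invariant, the map
\[
\xi\longmapsto\int_\Xi T_*\beta'(h^{-1}\xi)\,dm([h,T])
\]
is $\De$-equivariant. By Lemma \ref{lem:boundary}, it equals $\beta$. Since $\beta(\xi)$ is a Dirac mass, the integrand equals $\beta(\xi)$ almost everywhere. Fubini's theorem gives the claim.
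\end{proof}

In particular $E\ne\varnothing$. The definitions give
\[
RE=E,\qquad E\De'=E,\qquad EE^{-1}\subset R.
\]
So $E$ is a single coset of the discrete group $R$. Let $G$ act on $\End(\fh)$ by $(h_1,h_2)v=\Ad(h_1)v\Ad(h_2)^{-1}$. The set $D=\Ad(E)$ is $\Ga$-invariant, and its bounded subsets are finite. As $H$ has trivial center, the set in Proposition \ref{prop:avoid} is
\[
Z=\{\Ga(h_1,h_2)\ :\ h_1h_2^{-1}\in E\}.
\]
The claim says that $\mu(Z)=1$. By Proposition \ref{prop:avoid}, $\mu_n(Z)>0$ for infinitely many $n$. For these $n$ we have $g_n\in E$, and so $g_n\De'g_n^{-1}\subset EE^{-1}\subset R$. The lattices $\De$ and $g_n\De'g_n^{-1}$ both have finite index in $R$. Hence $\La_n$ is a lattice.
\end{proof}

\section{Lower bound for Cheeger constants for arbitrary lattices}\label{sec:general}

\subsection{The proof of Theorem \ref{thm:lattice}}
Passing to a finite index subgroup, we may write $X=\prod X_i$ and $\Ga=\prod\Ga_i$, where each $\Ga_i$ is an irreducible lattice in $\Isom(X_i)^\circ$ \cite[Chapter V]{Rag72}.

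\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We verify \eqref{eq:goal}, passing to subsequences freely. Let $g_nP$ be nearly periodic, with $g_n=(g_{i,n})_i$. Write $\Isom(P)^\circ=\prod_jH_j$ as a product of simple groups. For a set $J$ of indices, let $H_J=\prod_{j\in J}H_j$, and let $p_J$ be the projection to $H_J$.

The image $P^i$ of $P$ in $X_i$ is a point or a subspace. We discard the indices for which it is a point. For the others, $\Isom(P^i)^\circ$ is a quotient $H_{J_i}$ of $\Isom(P)^\circ$. Every $j$ belongs to some $J_i$. Put
\[
\La_n=(g_n^{-1}\Ga g_n)^P,\qquad\De_{i,n}=(g_{i,n}^{-1}\Ga_ig_{i,n})^{P^i}<H_{J_i}.
\]
An element of $G$ induces $h\in\Isom(P)^\circ$ on $P$ exactly when its components induce $p_{J_i}(h)$ on the $P^i$ and fix the discarded points. Therefore
\begin{equation}\label{eq:cap}
\La_n=\bigcap_ip_{J_i}^{-1}(\De_{i,n}).
\end{equation}

Each sequence $(\De_{i,n})_n$ is almost coamenable by Lemma \ref{lem:perm}. If $\Ga_i$ is arithmetic, apply Corollary \ref{cor:dense} and Lemma \ref{lem:arith}. If not, $X_i$ has rank one, and we apply Proposition \ref{prop:rankone}. We may thus assume that each index $i$ is of one of two kinds:
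\begin{enumerate}
\item[(i)] every $\De_{i,n}$ is an arithmetic lattice;
\item[(ii)] $J_i=\{j\}$, the space $P^i$ is real or complex hyperbolic, and all the $\De_{i,n}$ are conjugate in $H_j$ to one nonarithmetic lattice.
\end{enumerate}

Let $I$ be the set of indices of the first kind, let $J=\bigcup_{i\in I}J_i$, and put
\[
A_n=\{h\in H_J\ :\ p_{J_i}(h)\in\De_{i,n}\text{ for all }i\in I\}.
\]
If $I$ is empty, this group is trivial. Otherwise it is the group that the arithmetic lattice $\prod_{i\in I}\De_{i,n}$ induces on the image of $P$ in $\prod_{i\in I}P^i$. It contains $p_J(\La_n)$. By Lemma \ref{lem:perm}, Corollary \ref{cor:dense} and Lemma \ref{lem:arith}, it is an arithmetic lattice in $H_J$ for large $n$.

\medskip
\noindent\textbf{Claim.} If $i$ is of the second kind and $J_i=\{j\}$, then $j\notin J$.

\begin{proof}[Proof of Claim]
Suppose that $j\in J$. Decomposing $A_n$ into irreducible factors, we find $J'\subset J$ containing $j$ such that $B_n=p_{J'}(A_n)$ is an irreducible arithmetic lattice. We may take $J'$ independent of $n$. The groups $\La_n'=p_{J'}(\La_n)\subset B_n$ are almost coamenable in $H_{J'}$.

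If $J'=\{j\}$, then $\La_n'\subset\De_{i,n}\cap B_n$. After conjugation this contradicts Proposition \ref{prop:subarith}.

So $J''=J'\smallsetminus\{j\}$ is nonempty. The projection to $H_j$ is injective on the irreducible lattice $B_n$, and it maps $\La_n'$ into the discrete group $\De_{i,n}$. Let $\mathcal F_n\subset H_j$ be a Borel fundamental domain for the image of $\La_n'$. Each point of $\La_n'\bs(H_j\times H_{J''})$ has a unique representative $(x,y)$ with $x\in\mathcal F_n$. Sending the point to $y$ gives an $H_{J''}$-equivariant Borel map to $H_{J''}$. Hence the constant sequence of trivial subgroups is almost coamenable in $H_{J''}$. This contradicts Corollary \ref{cor:dense}.
\end{proof}

By the claim, \eqref{eq:cap} becomes
\[
\La_n=A_n\times\prod_{j\notin J}\ \bigcap_{i:\,J_i=\{j\}}\De_{i,n}.
\]
Suppose that $J_i=J_{i'}=\{j\}$ with $j\notin J$. The groups $\De_{i,n}\cap\De_{i',n}$ contain the projections of $\La_n$ to $H_j$, so they are almost coamenable. Apply Proposition \ref{prop:two}, after conjugation, to each such pair in turn. Along a subsequence, the lattices in each intersection above are pairwise commensurable. Then $\La_n$ is a product of lattices, and $g_nP$ is periodic.
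\end{proof}

\subsection{Critical exponents and submanifolds with boundary}
Let $P$ have rank one, and let $\La<\Isom(P)$ be discrete and torsion free with $\delta(\La)\ge\delta_P/2$. By \cite{Sul87} and \cite[Theorem 4.2]{Cor90}, we have $\lambda_0(\La\bs P)=\delta(\La)(\delta_P-\delta(\La))$. Cheeger's inequality then gives
\begin{equation}\label{eq:exp}
\Ch(\La\bs P)^2\le4\delta_P\,(\delta_P-\delta(\La)).
\end{equation}
Lattices and geometrically finite groups are finitely generated. By Selberg's lemma we may take them torsion free below, since finite index subgroups have the same critical exponent.

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Combine \eqref{eq:exp} with Theorem \ref{thm:gf} or Theorem \ref{thm:lattice}. The number $\delta_P$ takes only finitely many values, because there are finitely many $G$-orbits of subspaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
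For (1), apply Corollary \ref{cor:exp} to the lattice $\De\times\De'$ and the subspace $\{(z,g^{-1}z):z\in P\}$ of $P\times P$. This subspace is $P$ with distances multiplied by $\sqrt2$, and its stabilizer acts on it as $\De\cap g\De'g^{-1}$.

If (2) fails, there are arithmetic lattices $A_n$ with $\delta(\De\cap A_n)\to\delta_P$. By \eqref{eq:exp} and Lemma \ref{lem:cheeger}, the groups $\De\cap A_n$ are almost coamenable. This contradicts Proposition \ref{prop:subarith}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pieces}]
Write $M=\Ga\bs X$ and take $\eps$ from Theorem \ref{thm:gf}. The universal cover of $N$ immerses into a subspace $P$ of the same dimension, so there is a local isometry $N\to\Ga_P\bs P$. Choose smooth functions $f\ge0$ on $N$, vanishing near $\partial N$, with $\int f\to\vol(N)$ and $\int|\nabla f|\to\vol(\partial N)$. Summing them over the fibers gives
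\[
\Ch(\Ga_P\bs P)\le\vol(\partial N)/\vol(N)<\eps.
\]
So $P$ is periodic. Hence $N$ lies in a maximal proper totally geodesic submanifold of finite volume and dimension at least $2$. There are finitely many of these, by \cite[Theorem 1.1]{BFMS21} and \cite[Theorem 1.1]{BFMS23}.
\end{proof}

\end{document}
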